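# Haefliger's realization problem has a negative answer for Riemannian and Lie foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haefliger asked whether every compactly generated pseudogroup is the holonomy pseudogroup of a foliation of a closed manifold. We show that this fails for minimal pseudogroups of isometries, and even for dense subgroups of Lie groups. The maps $z+1$, $2z$, $3z$ of the hyperbolic plane generate a counterexample, and its dimension is the smallest possible. A second obstruction shows that $\mathrm{SL}_d(\mathbb Z[1/p])\subset \mathrm{SL}_d(\mathbb R)$ is a counterexample for every $d\ge3$. Both obstructions come from the fibration of a foliated manifold over its holonomy groupoid.

## 1. Introduction

A pseudogroup on a manifold $T$ is *realizable* if it is equivalent, in Haefliger's sense [H1], to the holonomy pseudogroup of a foliation of a closed manifold. The dimension of that manifold is not prescribed.

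Haefliger [H2, H3] found a necessary condition. A pseudogroup is *compactly generated* if some relatively compact open set $U\subset T$ meets every orbit, and the restriction to $U$ is generated by finitely many elements, each of which extends in the pseudogroup to a neighbourhood of the closure of its domain. He asked whether this condition is sufficient.

A central case is that of a dense subgroup $\Gamma$ of a connected Lie group $G$, acting on $G$ by left translations. We call $(\Gamma,G)$ compactly generated, or realizable, if this pseudogroup is. Realizability means that $\Gamma$ is the holonomy group of a Lie $G$-foliation of a closed manifold. By Molino's theory [Mo], these foliations are the building blocks of all Riemannian foliations. See [Gh, M1, M2] for the problem of describing their holonomy groups.

### Previous results

The answer is known to be positive in the following cases.

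- $G$ is compact, by the suspension construction.
- $G$ is nilpotent (Haefliger [H1]; see [Gh]).
- $G$ is simply connected and solvable, and $\Gamma$ contains a uniform polycyclic subgroup (Meigniez [M1]; see also [M2]).
- The pseudogroup is one-dimensional, orientable and taut (Meigniez [M4]). This includes the minimal case, in which all orbits are dense.

Meigniez [M3] gave a counterexample to the general question. It is a $C^\infty$ pseudogroup on the line with a closed orbit, and one of its generators is the identity on a half-line. It is neither minimal, nor real analytic, nor isometric. To my knowledge, no counterexample with any of these three properties was known.

### New results

Let $\mathrm{GA}$ be the group of maps $z\mapsto yz+x$ with $y>0$ and $x\in\mathbb R$. It acts simply transitively by isometries on the upper half-plane $\mathbb H^2$, and we identify it with $\mathbb H^2$.

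**Theorem A.** *Let $m,n\ge2$ be coprime integers, and let $\Gamma_{m,n}$ be the dense subgroup of $\mathrm{GA}$ generated by*
$$z\mapsto z+1,\qquad z\mapsto mz,\qquad z\mapsto nz .$$
*Then $(\Gamma_{m,n},\mathrm{GA})$ is compactly generated and is not realizable. For every $q\ge2$, the group $\mathrm{GA}\times\mathbb R^{q-2}$ also has a dense subgroup with these two properties.*

The pseudogroup of $\Gamma_{m,n}$ is minimal, isometric and holomorphic. By [M4], there is no minimal orientable counterexample of dimension one.

Theorem A uses the fact that $\mathrm{GA}$ is not unimodular. Our second obstruction does not. Write $\operatorname{cd}_{\mathbb Q}$ for rational cohomological dimension. A *Hadamard manifold* is a complete simply connected Riemannian manifold of nonpositive curvature.

**Theorem B.** *Let a connected Lie group $G$ act transitively by isometries on a Hadamard manifold $X$ of positive dimension. If $\Gamma\subset G$ is dense and $(\Gamma,G)$ is realizable, then*
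$$\operatorname{cd}_{\mathbb Q}\Gamma\ \ge\ \dim X+1 .$$

Linear flows on tori show that this bound is sharp.

**Theorem C.** *The following dense subgroups give compactly generated pairs that are not realizable:*

1. *$\mathrm{SL}_d(\mathbb Z[1/p])\subset\mathrm{SL}_d(\mathbb R)$, for every prime $p$ and every $d\ge3$;*
2. *a copy of $F_2\times F_2$ in $\mathbb R^2\times\mathrm{SU}(2)\times\mathrm{SU}(2)$, where $F_2$ is free of rank two.*

Thus the answer is negative for simple groups too. It is also negative for a product of an abelian group and a compact group, although it is positive for each factor.

All our non-realizability statements hold for $C^0$ foliations of closed topological manifolds, and for topological equivalence of pseudogroups.

### Method and credits

We start from the idea, developed by Jelenc [J], that a Riemannian foliation of a closed manifold is a Serre fibration over its holonomy groupoid, with fibre the holonomy cover of a leaf. It has classical antecedents in [Fe, H1, Mo]. Jelenc uses the fibration to compute homotopy groups. We use it as an obstruction: the lifting can be made equivariant and proper, so it controls the compactly supported cohomology of the leaves.

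The counting argument in §3.1 is inspired by Connes's measured Betti numbers [Co] and by the use of Følner sets in [CG]. The loops in §3.2 are the familiar quadrilaterals in a horocyclic product of two trees.

The new content is non-realizability. Compact generation in solvable groups is studied in [M2]. For $\mathrm{SL}_d(\mathbb Z[1/p])$ it corresponds to the lowest case of the finiteness theorem of Hartnick and Witzel [HW]. We give direct proofs of compact generation in §5.

## 2. The fibration

Let a discrete group $\Gamma$ act by isometries on a Hadamard manifold $X$. The action need not be faithful or proper.

A *development over $(\Gamma,X)$* consists of:

- a connected topological manifold $\hat M$ with a free, properly discontinuous, cocompact action of $\Gamma$;
- an equivariant topological submersion $D:\hat M\to X$.

The second condition means that $\hat M$ is covered by open *product charts* $P\times V$, with $V\subset X$ open, in which $D$ is the second projection.

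**Lemma 1.** *Let $G$ be a connected Lie group acting transitively by isometries on $X$, and let $\Gamma\subset G$. If $(\Gamma,G)$ is realizable, then there is a development over $(\Gamma,X)$.*

*Proof.* Let $(M,\mathcal F)$ be a realization. The equivalence of pseudogroups gives local submersions $f_i:U_i\to G$ that define $\mathcal F$. On overlaps, $f_i=\gamma_{ij}f_j$ for unique locally constant functions $\gamma_{ij}$ with values in $\Gamma$.

The germs of the maps $\gamma f_i$, for $\gamma\in\Gamma$, form a principal $\Gamma$-covering $\hat M\to M$. Evaluation is an equivariant submersion $D_0:\hat M\to G$. It is onto, because the images of the $f_i$ meet every $\Gamma$-orbit.

Suppose that $D_0(\hat x)=D_0(\hat y)$. These two germs identify transversals at the underlying points $x,y\in M$ with the same open set in $G$. By the definition of equivalence, the resulting germ between the transversals is the holonomy of a leafwise path from $x$ to $y$. The lift of this path joins $\hat x$ to $\hat y$ in a fibre of $D_0$.

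So $D_0$ is an open surjection with connected fibres, and $\hat M$ is connected. Compose $D_0$ with an orbit map $G\to X$. ∎

The next lemma is an equivariant form of the fibration property.

**Lemma 2.** *For every development there is a continuous map $\Phi:\hat M\times X\to\hat M$ such that*
$$D\Phi(x,y)=y,\qquad \Phi(x,Dx)=x,\qquad \Phi(\gamma x,\gamma y)=\gamma\,\Phi(x,y).$$
*For each $R$, its restriction to $\Delta_R=\{(x,y):d(Dx,y)\le R\}$ is proper.*

In particular $D$ is a Serre fibration: a path $\sigma$ starting at $Dx$ lifts to $t\mapsto\Phi(x,\sigma(t))$, continuously in $x$ and $\sigma$.

*Proof.* Choose product charts $U_1,\dots,U_\ell$ whose translates cover $\hat M$, each disjoint from its own nontrivial translates. Choose a $\Gamma$-invariant partition of unity $\lambda_1,\dots,\lambda_\ell$ with $\operatorname{supp}\lambda_i\subset\Gamma U_i$.

For $z\in\gamma U_i$ and $y\in D(\gamma U_i)$, let $h_i(z,y)$ be the point obtained from $z$ by replacing its second coordinate in the translated chart by $y$. The map $h_i$ is continuous and equivariant on an open subset of $\hat M\times X$, and $h_i(z,Dz)=z$.

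Given $(x,y)$, let $\sigma:[0,1]\to X$ be the geodesic from $Dx$ to $y$, and put $y_i=\sigma(\lambda_1(x)+\dots+\lambda_i(x))$. Set $x_0=x$ and
$$x_i=\begin{cases}h_i(x_{i-1},y_i)&\text{where this is defined},\\ x_{i-1}&\text{where }x\notin\operatorname{supp}\lambda_i .\end{cases}$$
Both conditions are open. Where both hold, $y_i=y_{i-1}=Dx_{i-1}$, so the two formulas agree. By induction, $x_i$ is continuous and equivariant on an invariant open neighbourhood of the graph of $D$. It satisfies $Dx_i=y_i$, and it equals $x$ on the graph.

The action on $\hat M$ is cocompact and the action on $X$ is isometric. Hence the last neighbourhood contains $\Delta_\varepsilon$ for some $\varepsilon>0$. So $\Phi_0(x,y)=x_\ell$ satisfies the three identities on $\Delta_\varepsilon$.

For arbitrary $(x,y)$, let $p_j$ be the point of $\sigma$ at distance $\min(j\varepsilon,d(Dx,y))$ from $Dx$. Put $z_0=x$ and $z_j=\Phi_0(z_{j-1},p_j)$. This sequence is eventually constant, locally uniformly in $(x,y)$. Its final value defines $\Phi$.

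Finally, $\Gamma$ acts cocompactly on $\Delta_R$ and properly on $\hat M$. So any continuous equivariant map $\Delta_R\to\hat M$ is proper. ∎

**Lemma 3.** *Let $o\in X$, let $L=D^{-1}(o)$, and put $r=\Phi(\cdot,o)$. Then $r:\hat M\to L$ is a retraction, so $L$ is connected. The map $(r,D):\hat M\to L\times X$ is proper and has a left inverse up to proper homotopy.*

*Proof.* Let $\sigma_x$ be the geodesic from $Dx$ to $o$. The homotopy
$$H(x,t)=\Phi\big(\Phi(x,\sigma_x(t)),\,Dx\big)$$
joins the identity to the composite of $(r,D)$ with $\Phi|_{L\times X}$. The three maps $(r,D)$, $\Phi|_{L\times X}$ and $H$ commute with the projections to $X$. Over the closed ball of radius $R$ about $o$, they evaluate $\Phi$ only on $\Delta_R$. They are therefore proper by Lemma 2. ∎

We also use the fact that a closed topological manifold is homotopy equivalent to a finite CW complex [W]. Passing to covers gives an equivariant homotopy equivalence
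$$\hat M\simeq\hat Y, \tag{1}$$
where $\hat Y$ is a free $\Gamma$-CW complex with finitely many orbits of cells. By cocompactness it is a proper homotopy equivalence.

From now on, homology and cohomology have rational coefficients.

## 3. The affine group

In this section $G=\mathrm{GA}=\mathbb H^2$. We write $\tau_a(z)=z+a$ and $\delta_t(z)=tz$. Hyperbolic area $\mu=dx\,dy/y^2$ is left invariant. Right multiplication by $\delta_t$ sends $(x,y)$ to $(x,ty)$, so
$$\mu(W\delta_t)=t^{-1}\mu(W). \tag{2}$$

### 3.1. A restriction on the leaves

**Proposition 4.** *Let $\Gamma\subset\mathrm{GA}$, and let $L$ be a fibre of a development over $(\Gamma,\mathbb H^2)$. If a continuous map $f:L\to S^1$ is constant outside a compact set, then $f$ has degree zero on every loop in $L$.*

*Proof.* Write $L=D^{-1}(o)$. Suppose that $f$ is constant outside the compact set $Z$ and has nonzero degree on a loop $c$. Let $\phi:H_1(\hat M)\to\mathbb Q$ be induced by $f\circ r$. Then $\phi([c])\neq0$.

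*Step 1: nearby translates of $c$ are independent.* Suppose that $d(\gamma o,o)\le1$ and $\phi(\gamma[c])\ne0$. Then the loop $\gamma c$ meets
$$r^{-1}(Z)\cap D^{-1}\big(\bar B(o,1)\big).$$
This set is compact by Lemma 3, so there are only finitely many such $\gamma$. Hence there is a neighbourhood $U$ of $1$ in $G$ such that $\phi(\gamma[c])=0$ for all $\gamma\in\Gamma\cap U$ other than $1$. It follows that
$$E\subset\Gamma,\quad E^{-1}E\subset U\quad\Longrightarrow\quad (\gamma[c])_{\gamma\in E}\ \text{ is linearly independent.} \tag{3}$$
Indeed, applying $\phi\circ\gamma_0^{-1}$ to a linear relation isolates the coefficient of $\gamma_0[c]$.

*Step 2: an upper bound for ranks.* Fix a compact set $K\subset\hat M$ such that the translates of its interior cover $\hat M$. The equivalence (1) maps $K$ into a finite subcomplex of $\hat Y$. Let $C$ be the number of one-cells of this subcomplex. For every finite $E\subset\Gamma$, equivariance gives
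$$\dim\operatorname{im}\big(H_1(EK)\to H_1(\hat M)\big)\le C\,|E| . \tag{4}$$

*Step 3: counting in each fibre.* Let $W\subset G$ be any compact set with $WW^{-1}\subset U$. For $w\in W$, the loop $c_w=\Phi(c,w)$ lies in $D^{-1}(w)$ and is homotopic to $c$ in $\hat M$. All these loops lie in one compact set. So they lie in $SK$ for some finite $S\subset\Gamma$, which depends on $W$.

The group $\Gamma$ is solvable, hence amenable. So there is a nonempty finite set $F\subset\Gamma$ with $|FS|\le2|F|$. For $g\in G$ put
$$F_g=\{\gamma\in F: g\in\gamma W\},\qquad E_g=\{\eta\in FS: g\in\eta D(K)\}.$$

We have $F_g^{-1}F_g\subset WW^{-1}\subset U$. By (3), the classes $\gamma[c]$ with $\gamma\in F_g$ are independent. If $\gamma\in F_g$ and $g=\gamma w$, then $\gamma[c]$ is represented by the loop
$$\gamma c_w\ \subset\ D^{-1}(g)\cap FSK\ \subset\ E_gK .$$
So (4) gives $|F_g|\le C|E_g|$. Integrating over $g$ with respect to $\mu$, we obtain
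$$|F|\,\mu(W)\le C\,|FS|\,\mu(D(K)).$$
Therefore
$$\mu(W)\le 2C\,\mu(D(K)). \tag{5}$$

*Step 4.* The right side of (5) does not depend on $W$. Choose a compact neighbourhood $W_0$ of $1$ with $W_0W_0^{-1}\subset U$. For every $t>0$, the set $W=W_0\delta_t$ satisfies $WW^{-1}=W_0W_0^{-1}$. By (2), its area tends to infinity as $t\to0$. This contradicts (5). ∎

### 3.2. The group $\Gamma_{m,n}$ violates the restriction

**Proposition 5.** *There is no development over $(\Gamma_{m,n},\mathbb H^2)$.*

*Proof.* Put $\Gamma=\Gamma_{m,n}$ and suppose that a development exists. We construct a fibre, a map and a loop that contradict Proposition 4.

Write $(a,i,j)$ for the map $z\mapsto m^in^jz+a$, where $a\in\mathbb Z[1/mn]$ and $i,j\in\mathbb Z$. These are the elements of $\Gamma$, and
$$(a,i,j)(b,k,l)=(a+m^in^jb,\ i+k,\ j+l).$$
Define $u,v:\Gamma\to\{0,1\}$ by
$$u(a,i,j)=1\iff i\ge0\text{ and }a\in\mathbb Z[1/n],$$
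$$v(a,i,j)=1\iff j\ge0\text{ and }a\in\mathbb Z[1/m].$$

*Step 1: loops in the Cayley graph.* We use the Cayley graph with an edge from $\gamma$ to $\gamma s$ for each $s\in\{\tau_1,\delta_m,\delta_n\}$. For an integer $h\ge1$, put $y=(mn)^h$ and $o_h=(0,h,h)\in G$.

Define a staircase in $\mathbb Z^2$ starting at $(h,h)$. At $(i,j)$, decrease $j$ by one if $m^in^j\ge y$, and increase $i$ by one otherwise. Stop when $j=-1$, say at $(I,-1)$. Along this staircase, $i\ge h$ and $y/n\le m^in^j\le my$.

Exchanging the roles of the two coordinates gives a second staircase, from $(h,h)$ to some $(-1,J)$. Along it, $j\ge h$ and $y/m\le m^in^j\le ny$.

Put $\alpha=m^I/n$ and $\beta=n^J/m$. Since $m$ and $n$ are coprime,
$$\alpha\in\mathbb Z[1/n]\setminus\mathbb Z[1/m],\qquad \beta\in\mathbb Z[1/m]\setminus\mathbb Z[1/n].$$

Starting at $(a,h,h)$, follow the first staircase, multiply on the right by $\tau_{\pm1}$, and return along the staircase. This edge path ends at $(a\pm\alpha,h,h)$. The second staircase changes $a$ by $\pm\beta$ in the same way. We obtain a loop $Q_h$ with four sides, whose corners are the points $(a,h,h)$ for $a=0,\alpha,\alpha+\beta,\beta$. Its vertices have the following properties.

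| Side | Values of $a$ | Exponent | Function |
|---|---|---|---|
| 1 | $0,\ \alpha$ | $i\ge h$ | $u=1$ |
| 2 | $\alpha,\ \alpha+\beta$ | $j\ge h$ | $v=0$ |
| 3 | $\alpha+\beta,\ \beta$ | $i\ge h$ | $u=0$ |
| 4 | $\beta,\ 0$ | $j\ge h$ | $v=1$ |

Every vertex $\gamma=(a,i,j)$ of $Q_h$ satisfies $m^in^j/y\in[1/mn,\,mn]$ and $a/y\in[0,\,m+n]$. These two numbers are the coefficients of $o_h^{-1}\gamma$. Hence $\gamma^{-1}o_h$ lies in a compact set $B\subset G$ that does not depend on $h$.

*Step 2: moving the loops into fibres.* Since $\hat M$ is connected, there is a continuous equivariant map from the Cayley graph to $\hat M$. Let $K_0$ be the image of the edges at the identity.

Map $Q_h$ to $\hat M$ and apply $\Phi(\cdot,o_h)$. This gives a loop $c_h$ in the fibre $L_h=D^{-1}(o_h)$. By equivariance, an edge of $Q_h$ with endpoint $\gamma$ is sent into $\gamma K_1$, where
$$K_1=\Phi(K_0\times B).$$
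This set is compact and does not depend on $h$.

*Step 3: a map to the boundary of a square.* Choose a continuous compactly supported function $\rho\ge0$ on $\hat M$ with $\sum_\gamma\rho(\gamma^{-1}x)=1$ for all $x$. Define $\bar u,\bar v:\hat M\to[0,1]$ by
$$\bar u(x)=\sum_\gamma u(\gamma)\rho(\gamma^{-1}x),\qquad \bar v(x)=\sum_\gamma v(\gamma)\rho(\gamma^{-1}x).$$
Put $K=K_1\cup\operatorname{supp}\rho$. The translates of $K$ cover $\hat M$, and the set $S=\{s\in\Gamma:sK\cap K\ne\emptyset\}$ is finite. Choose $N$ such that every $(b,k,l)\in S$ satisfies
$$|k|\le N,\qquad |l|\le N,\qquad (mn)^Nb\in\mathbb Z .$$

Let $\gamma=(a,i,j)$ and $s=(b,k,l)\in S$. If $i\ge N$, then $i+k\ge0$ and $m^in^jb\in\mathbb Z[1/n]$, so $u(\gamma s)=u(\gamma)$. In the same way, $j\ge N$ implies $v(\gamma s)=v(\gamma)$. At a point of $\gamma K$, only elements of $\gamma S$ contribute to the two sums. Hence, for $x\in\gamma K$,
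$$i\ge N\ \Rightarrow\ \bar u(x)=u(\gamma),\qquad\quad j\ge N\ \Rightarrow\ \bar v(x)=v(\gamma). \tag{6}$$

If $\gamma K$ meets $L_h$, then $o_h^{-1}\gamma\in D(K)^{-1}$. So there is a constant $R$, independent of $h$, such that all these $\gamma$ satisfy
$$y/R\le m^in^j\le Ry,\qquad |a|\le Ry. \tag{7}$$

Now fix $h\ge N$ so large that $y>R(mn)^N$. Then (7) forces $i\ge N$ or $j\ge N$. By (6), at each point of $L_h$ at least one of $\bar u,\bar v$ equals $0$ or $1$. We therefore have a map
$$(\bar u,\bar v):L_h\to\partial\big([0,1]^2\big).$$
By the table, Step 2 and (6), it sends the four sides of $c_h$ into the sides $\bar u=1$, $\bar v=0$, $\bar u=0$, $\bar v=1$ of the square, in this cyclic order. So it has degree $\pm1$ on $c_h$.

*Step 4: compact support.* Suppose that $x\in L_h$ and $\bar u(x)\bar v(x)>0$. Then there are $\gamma=(a,i,j)$ and $s=(b,k,l)\in S$ with
$$x\in\gamma K,\qquad u(\gamma)=1,\qquad v(\gamma s)=1 .$$
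Thus $i\ge0$, $j\ge-N$, $a\in\mathbb Z[1/n]$ and $a+m^in^jb\in\mathbb Z[1/m]$. Since $n^{2N}m^in^jb\in\mathbb Z[1/m]$, it follows that
$$n^{2N}a\in\mathbb Z[1/m]\cap\mathbb Z[1/n]=\mathbb Z .$$
Together with (7), these conditions leave only finitely many $\gamma$. Hence $\bar u\bar v$ vanishes outside a compact subset of $L_h$.

Collapse the two adjacent sides $\bar u=0$ and $\bar v=0$ of the square to a point. This is a homotopy equivalence from the boundary of the square to a circle. The resulting map $f:L_h\to S^1$ is constant outside a compact set and has degree $\pm1$ on $c_h$. This contradicts Proposition 4. ∎

## 4. Proof of Theorem B

Put $q=\dim X$. By Lemma 1 there is a development over $(\Gamma,X)$. Let $L$ be a fibre.

If $L$ were compact, Lemma 3 would make $D$ proper, and $\Gamma$ would act properly discontinuously on $X$. This is impossible, because $\Gamma$ is dense in $G$. So $L$ is connected and noncompact, and $H^0_c(L)=0$.

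By Lemma 3, $H^i_c(\hat M)$ is a direct summand of $H^i_c(L\times X)$. Since $X$ is diffeomorphic to $\mathbb R^q$, the latter group is $H^{i-q}_c(L)$. Therefore
$$H_c^i(\hat M)=0\qquad\text{for } i\le q. \tag{8}$$

Let $C_*$ be the rational cellular chain complex of the complex $\hat Y$ in (1). For a $\mathbb Q\Gamma$-module $V$, put
$$h^i(V)=H^i\big(\operatorname{Hom}_{\mathbb Q\Gamma}(C_*,V)\big).$$
Each $C_i$ is finitely generated and free. So $h^*$ commutes with direct sums and turns short exact sequences into long exact sequences. Moreover $h^i(\mathbb Q\Gamma)=H^i_c(\hat Y)$; see [Br, VIII.7]. By (8), $h^i(P)=0$ for every projective module $P$ and every $i\le q$.

Suppose that $\operatorname{cd}_{\mathbb Q}\Gamma\le q$. Then there are exact sequences
$$0\to Z_{j+1}\to P_j\to Z_j\to0\qquad(0\le j<q),$$
where $Z_0=\mathbb Q$ and the modules $P_0,\dots,P_{q-1},Z_q$ are projective. Since $h^j(P_j)=0$, the connecting maps give injections
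$$\mathbb Q=h^0(Z_0)\hookrightarrow h^1(Z_1)\hookrightarrow\dots\hookrightarrow h^q(Z_q)=0 .$$
This is a contradiction. ∎

## 5. Compact generation, and proofs of Theorems A and C

### 5.1. A criterion

Let $\Gamma$ be a dense subgroup of a connected Lie group $G$. *Bounded* will mean relatively compact in $G$.

Call a set $E\subset\Gamma$ *controlled* if there are a finite set $S\subset\Gamma$ and a compact set $B\subset G$ with the following property. Every element of $E$ is a product $s_1\cdots s_k$ of elements of $S$ whose initial products $s_1\cdots s_j$, for $0\le j\le k$, all lie in $B$.

Concatenating and reversing words gives two rules.

- **(C1)** Finite sets are controlled. Subsets, finite unions, products $EE'$ and inverses $E^{-1}$ of controlled sets are controlled.
- **(C2)** Let $E$ be controlled and let $B\subset G$ be compact. The products $e_1\cdots e_k$ of elements of $E$ whose initial products all lie in $B$ form a controlled set.

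**Lemma 6.** *If every bounded subset of $\Gamma$ is controlled, then $(\Gamma,G)$ is compactly generated.*

*Proof.* Let $V\subset G$ be nonempty, open and bounded. Choose $S$ and $B$ for the bounded set $\Gamma\cap VV^{-1}$. The terminal products $s_j\cdots s_k$ of the corresponding words lie in $B^{-1}B$.

Choose a bounded open set $U\supset B^{-1}BV$. It meets every orbit. By density there is a finite set $S'\subset\Gamma$ with $U\subset S'V$.

Suppose that $x,\gamma x\in U$. Choose $a,b\in S'$ with $a^{-1}x\in V$ and $b^{-1}\gamma x\in V$. Then $b^{-1}\gamma a\in VV^{-1}$, so
$$\gamma=b\,s_1\cdots s_k\,a^{-1}$$
with $s_1\cdots s_k$ as above. When these factors are applied to $x$ one at a time, all intermediate points lie in $U$.

Hence the restriction of the pseudogroup to $U$ is generated by the maps $s|_{U\cap s^{-1}U}$ for $s\in S\cup S'$. Each of these extends to all of $G$. ∎

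### 5.2. Proof of Theorem A

We use an elementary rearrangement fact. If finitely many real numbers and their sum all lie in $[-R,R]$, then they can be ordered so that all partial sums lie in $[-R,R]$. To do this, add a term of sign opposite to the current sum whenever one is available, and add any term otherwise.

Put $P=\{m^in^j:i,j\in\mathbb Z\}$. It is dense in $(0,\infty)$, because $\log m/\log n$ is irrational. So $\Gamma_{m,n}$ is dense in $\mathrm{GA}$.

Rearranging sums of the numbers $\pm\log m$ and $\pm\log n$ shows that bounded sets of dilations $\delta_t$, with $t\in P$, are controlled. Put $P_0=P\cap[1,mn]$. By (C1), the translations
$$\tau_{\pm t}=\delta_t\,\tau_{\pm1}\,\delta_t^{-1}\qquad(t\in P_0)$$
form a controlled set.

The set $P_0$ generates $\mathbb Z[1/mn]$ additively. Indeed, for each $k\ge0$ it contains numbers $m^{-k}n^j$ and $m^in^{-k}$ with $i,j\ge0$. After multiplication by $(mn)^k$, these become the coprime integers $n^{j+k}$ and $m^{i+k}$. So they generate $(mn)^{-k}\mathbb Z$.

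By rearrangement and (C2), bounded sets of translations in $\Gamma_{m,n}$ are controlled. Every element of $\Gamma_{m,n}$ has the form $\tau_a\delta_t$, so all bounded subsets are controlled. Lemma 6 gives compact generation. Lemma 1 and Proposition 5 give non-realizability.

For $q>2$, put $\Lambda=(\mathbb Z+\sqrt2\,\mathbb Z)^{q-2}$ and consider the dense subgroup $\Gamma_{m,n}\times\Lambda$ of $\mathrm{GA}\times\mathbb R^{q-2}$. Its bounded subsets are controlled, by rearrangement in each coordinate and (C1). So the pair is compactly generated.

A realization would give a development over $(\Gamma_{m,n}\times\Lambda,\mathbb H^2)$, by Lemma 1. Its quotient by $\Lambda$ would be a development over $(\Gamma_{m,n},\mathbb H^2)$, contrary to Proposition 5. ∎

### 5.3. Proof of Theorem C(1)

Put $\mathcal O=\mathbb Z[1/p]$ and $\Gamma=\mathrm{SL}_d(\mathcal O)$. This group is dense in $\mathrm{SL}_d(\mathbb R)$, because its closure contains all elementary matrices $e_{ij}(t)$ with $t\in\mathbb R$.

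**Non-realizability.** The group $\Gamma$ acts on the Bruhat–Tits building of $\mathrm{SL}_d(\mathbb Q_p)$, which is contractible of dimension $d-1$. The cell stabilizers are commensurable with $\mathrm{SL}_d(\mathbb Z)$. By Borel and Serre [BS], that group has virtual cohomological dimension $d(d-1)/2$. The spectral sequence of the action [Br, VII.7] gives
$$\operatorname{cd}_{\mathbb Q}\Gamma\le\frac{d(d-1)}2+d-1=\dim\big(\mathrm{SL}_d(\mathbb R)/\mathrm{SO}(d)\big).$$
By Theorem B, the pair is not realizable.

**Compact generation.** We verify the hypothesis of Lemma 6 in three steps.

*(a) Bounded sets of elementary matrices in $\Gamma$ are controlled.* Put $t_k=p^{-2^k}$. For distinct indices $i,j,l$ we have
$$e_{ij}(\pm t_{k+1})=[e_{il}(\pm t_k),\,e_{lj}(t_k)].$$
By induction, this writes each $e_{ij}(\pm t_k)$ as a word in the finitely many elementary matrices with parameter $\pm t_0$.

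Fix a left-invariant Riemannian metric. Let $r_k$ be the largest distance from $1$ of an initial product of one of these words. Then $r_{k+1}\le r_k+ct_k$ for a constant $c$. So the $r_k$ are bounded, and the matrices $e_{ij}(\pm t_k)$ form a controlled set. Every element of $\mathcal O$ is an integer multiple of some $t_k$, so (C2) proves (a).

*(b) Bounded subsets of the upper left block $\mathrm{SL}_2(\mathcal O)$ are controlled in $\Gamma$.* Let $\gamma$ range over such a subset. All bounds below are uniform in $\gamma$. By Smith normal form,
$$\gamma=g\operatorname{diag}(p^k,p^{-k})\,g',\qquad g,g'\in\mathrm{SL}_2(\mathbb Z),\quad k\ge0 .$$
Only finitely many $\gamma$ have $k=0$, so assume $k>0$. The lattices
$$\Lambda_j=g\operatorname{diag}(p^j,p^{-j})\,\mathbb Z^2\qquad(0\le j\le k)$$
run from $\mathbb Z^2$ to $\gamma\mathbb Z^2$. They have covolume one and satisfy $p\Lambda_j\subset\Lambda_{j+1}\subset p^{-1}\Lambda_j$.

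Fix $\varepsilon>0$ with $p\varepsilon^2<1$, so small that no lattice $\gamma\mathbb Z^2$ has a nonzero vector shorter than $\varepsilon$. Call $j$ *thin* if $\Lambda_j$ has such a vector. The indices $0$ and $k$ are not thin. Vectors shorter than $\varepsilon$ in equal or consecutive lattices are parallel, because their determinant lies in $p^{-1}\mathbb Z$.

Consider a maximal run $s,\dots,t$ of thin indices. The shortest vectors of $\Lambda_s$ and $\Lambda_t$ are parallel. They have length at least $\varepsilon/p$, because $s-1$ and $t+1$ are not thin. Discard the indices strictly between $s$ and $t$, and do this for every run.

The remaining lattices have no nonzero vector shorter than $\varepsilon/p$. So they have positively oriented bases $\gamma_j\in\mathrm{SL}_2(\mathcal O)$ in a fixed bounded set. We take $\gamma_0=1$ and $\gamma_k=\gamma$. For the other indices we take reduced bases, whose first vector is a shortest vector.

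If $j$ and $j+1$ both remain, then $\gamma_j^{-1}\gamma_{j+1}$ is bounded and has entries in $p^{-1}\mathbb Z$. So it lies in a finite set.

For the two ends of a run, $\gamma_s^{-1}\gamma_t$ is bounded and upper triangular. Its diagonal entries are mutually inverse bounded units of $\mathcal O$, so they take finitely many values. These matrices form a controlled set, by (a) and (C1).

Now $\gamma$ is the product of the successive quotients, and the initial products are the $\gamma_j$. So (C2) proves (b).

*(c) Reduction to $\mathrm{SL}_2$.* Let $3\le \ell\le d$, and let $\gamma$ range over a bounded subset of $\mathrm{SL}_\ell(\mathcal O)$. Let $(a_1,\dots,a_\ell)$ be the last row of $\gamma$. After a signed permutation of the columns, $|a_1|$ is bounded away from zero.

The row is unimodular. By the Chinese remainder theorem, there are $b_3,\dots,b_\ell\in\mathcal O$ such that
$$a_2'=a_2+b_3a_3+\dots+b_\ell a_\ell$$
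is coprime to $a_1$. Only the classes of the $b_i$ modulo $a_1\mathcal O$ matter, and $a_1\mathcal O$ is dense in $\mathbb R$. So we may take $|b_i|\le1$.

Next solve $xa_1+ya_2'=1-a_\ell$ in $\mathcal O$. We may change $y$ modulo $a_1\mathcal O$, so we take $|y|\le1$. Then $x$ is bounded too.

Thus a bounded number of elementary column operations with bounded coefficients makes the last diagonal entry equal to $1$. Further such row and column operations clear the rest of the last row and column. What remains is a bounded element of $\mathrm{SL}_{\ell-1}(\mathcal O)$.

By induction on $\ell$, using (a), (b) and (C1), every bounded subset of $\Gamma$ is controlled. ∎

### 5.4. Proof of Theorem C(2)

Let $F$ be free on $a,b$. Let $\pi:F\to\mathbb Z^2$ be its abelianization, and let $\iota:F\to\mathrm{SU}(2)$ be an embedding. Embed $\Gamma=F\times F$ in $G=\mathbb R^2\times\mathrm{SU}(2)^2$ by
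$$(w,w')\mapsto\big(\pi(w)+\sqrt2\,\pi(w'),\ \iota(w),\ \iota(w')\big).$$

Proper closed subgroups of $\mathrm{SU}(2)$ are virtually abelian. So $[F,F]\times[F,F]$ is dense in $\mathrm{SU}(2)^2$. The projection of $\Gamma$ to $\mathbb R^2$ is dense as well, so $\Gamma$ is dense in $G$. Since $\operatorname{cd}_{\mathbb Q}\Gamma=2$, Theorem B with $X=\mathbb R^2$ shows that $(\Gamma,G)$ is not realizable.

A subset of $\Gamma$ is bounded exactly when its projection to $\mathbb R^2$ is bounded. Any word in one factor $F$ can be spelled letter by letter, inserting letters of the other factor to keep this projection in a fixed ball. So there are controlled sets $E_1$ and $E_2$ that project onto the first and second factor respectively.

Conjugating $(1,[a,b]^{\pm1})$ by elements of $E_2$ and using (C1), we see that
$$\{(1,\,w[a,b]^{\pm1}w^{-1}):w\in F\}$$
is controlled. It generates the bounded subgroup $1\times[F,F]$, which is therefore controlled by (C2).

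Finally, let $\gamma$ range over a bounded subset of $\Gamma$. Choose $e\in E_1$ with the same first coordinate as $\gamma$. Then $e^{-1}\gamma=(1,w)$, where $\pi(w)$ lies in a finite set. So the elements $e^{-1}\gamma$ lie in finitely many cosets of $1\times[F,F]$. By (C1), the bounded subset is controlled, and Lemma 6 gives compact generation. ∎
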